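\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\ind}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{Optimal random access without carrier sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Consider finitely many queues sharing a wireless medium, with conflicts described by an arbitrary graph. Each station sees its own queue and learns whether its own transmissions succeed. It cannot listen to the medium, and it knows neither the graph, nor the arrival rates, nor the reliability of its links. We construct a single learning procedure, with no parameter to tune, which is stable on the whole interior of the capacity region of a centralized scheduler. We also prove that polynomial backoff, which has this property on the complete graph, can be unstable at arbitrarily small load on other graphs.
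\end{abstract}

\section{Introduction}

Random access goes back to the Aloha network of Abramson \cite{abr}. Several stations store packets and transmit them over a shared medium. Conflicting transmissions are lost, and a station only finds out, through an acknowledgement, whether its own packet went through.

The central question is how much capacity this lack of coordination costs. The benchmark is the Max-Weight rule of Tassiulas and Ephremides \cite{te}, a centralized scheduler which is stable on the whole interior of the capacity region. A procedure with this property is called \emph{optimal}. When all stations are in conflict, H{\aa}stad, Leighton and Rogoff \cite{hlr} proved that superlinear \emph{polynomial backoff} is optimal. Goldberg and MacKenzie \cite{gm} extended this theorem to client--server systems. For a general conflict graph, it remained open whether polynomial backoff, or any other fully distributed procedure, is optimal (see \cite[Section~1.1]{sst}).

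Progress on general graphs came from giving the stations more information. Jiang and Walrand \cite{jw} and Rajagopalan, Shah and Shin \cite{rss} let each station sense the activity of its neighbors, and use Glauber dynamics to imitate Max-Weight (see also \cite{gs,ss}). Shah, Shin and Tetali \cite{sst} then obtained an optimal procedure in discrete time, with collisions and without any exchange of messages. Their theorem is the closest to ours. It rests on three assumptions: (i) a silent station learns whether one of its neighbors has transmitted (\emph{carrier sensing}); (ii) a transmission fails only when there is a conflict, so that collisions are recognized; (iii) a station has a single link, and so does not have to find out which of its links are good.

Less is known once these assumptions are weakened. Without carrier sensing, Stolyar \cite{sto} attains the region achievable by independent transmissions, which can be a vanishing fraction of the capacity region. Kim, Ni, Srikant and Vaidya \cite{knsv} attain a prescribed fraction of the capacity region under imperfect sensing, by tuning the access probabilities. The payoff-based dynamics of Marden, Young and Pao \cite{myp}, adapted to networks in \cite{rr}, give approximate optimality in terms of a perturbation parameter common to all players. Unknown service rates are treated in \cite{sbp,flw} for bipartite systems in which a server selects one of the packets it receives. There the stations are synchronized, and they either share randomness or send bids. To our knowledge, no optimal procedure was known for general graphs under the original feedback of Aloha, and the case of polynomial backoff was undecided.

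We settle both questions. Our main result is a procedure which is optimal on every conflict graph and needs none of (i), (ii) and (iii). The stations are anonymous, they share no slot counter and no randomness, and they transmit only when they have a packet. Our second result is that superlinear polynomial backoff guarantees no positive fraction of the capacity region.

The construction follows an idea of Bravo and Faure \cite{bf}, who study repeated games in which players see only their realized payoffs and cannot move freely between actions. Such a player cannot play a best response. She can, however, run a Markov chain whose invariant measure is the Gibbs measure of her payoff estimates. If the inverse temperature grows more slowly than a logarithm, time averages follow this measure, and no constant of the game needs to be known. Here the payoff is the acknowledgement, and the queue length takes the place of time. The new difficulty is that a station can test a link only by destroying the packets of its neighbors. Its tests must therefore become rare even when its own queue is short. We let their frequency decay fast enough for the damage to vanish, and slowly enough to leave the Gibbs measure unchanged on the exponential scale.

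Section~\ref{s:model} contains the model, the procedure and the results. Section~\ref{s:prel} states the averaging principle on which the analysis rests and relates it to \cite{bf}. The main result is proved in Section~\ref{s:proof}. The auxiliary estimates and the analysis of polynomial backoff are in the Appendix.

\section{The Model}\label{s:model}

\subsection{Setting}

There are $N$ stations. Station $i$ owns a finite nonempty set $S^i$ of \emph{links}, for instance one per channel. Let $V$ be the disjoint union of these sets, and let $i(v)$ be the owner of $v\in V$. The \emph{conflict graph} is an undirected graph on $V$ in which any two links with the same owner are adjacent. We write $\cI$ for the family of its independent sets.

Time is divided into slots $t=0,1,\dots$ Let $Q_i(t)$ be the number of packets at station $i$ at the beginning of slot $t$. A station with a nonempty queue may transmit one packet on one of its links. A transmission on $v$ succeeds if and only if no adjacent link is used in the same slot and $c_v(t)=1$, where $c_v(t)$ is a Bernoulli variable with mean $\mu_v\in(0,1]$. Let $g_t^i=1$ if station $i$ transmits successfully in slot $t$, and $g_t^i=0$ otherwise. Then
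\[
Q_i(t+1)=Q_i(t)-g_t^i+A_i(t),
\]
where $A_i(t)$ is a Bernoulli variable with mean $\lambda_i$. All the variables $c_v(t)$ and $A_i(t)$ are independent.

Station $i$ observes $Q_i(t)$ and $g_t^i$, and nothing else. In particular, it learns nothing while it is silent, and it cannot tell a collision from a loss.

For $\sigma\in\cI$ put $r_i(\sigma)=\sum_{v\in\sigma\cap S^i}\mu_v$. The \emph{capacity region} $\Lambda$ is the set of $\lambda\in\mathbb R_+^N$ which are dominated by a convex combination of the vectors $r(\sigma)$. Even a centralized scheduler which knows the graph and $\mu$ cannot serve rates outside $\Lambda$. If $\lambda$ is interior to $\Lambda$, then $0<\lambda_i<1$ for all $i$, and $\lambda+(\varepsilon,\dots,\varepsilon)\in\Lambda$ for some $\varepsilon>0$.

A \emph{procedure} is a time-homogeneous randomized rule, with countable memory, which each station applies to its own observations. The queues and the memories then form a Markov chain $(X_t)_t$.

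\begin{definition}\label{d:stable}
A procedure is \emph{stable} if $(X_t)_t$ has an aperiodic positive recurrent state which is reached in finite mean time from every state, and if the queue lengths have finite mean under the invariant distribution.
\end{definition}

The invariant distribution is then unique, and the law of $X_t$ converges to it from every initial state.

\subsection{Payoff-based access procedure}

For $q,b\ge0$ define
\[
\beta(q)=\sqrt{\ln(e+q)},\qquad m(q)=\lceil\ln^2(e+q)\rceil,\qquad \varphi(b)=\frac1{2\ln(e+b)}.
\]
For each of its links $v$, a station stores a \emph{counter} $b_v\in\{0,1,\dots\}$ and a rational \emph{estimate} $R_v\in[0,1]$. The station is either \emph{idle} or \emph{holds} one of its links. In the second case it also stores two integers $0\le k\le a$.

In each slot, a station with queue length $q$ applies the following \emph{choice rule}. All variables are read at the beginning of the slot.
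\begin{itemize}
\item[(a)] If $q=0$, it is silent, and it is idle in the next slot.
\item[(b)] If $q>0$ and it is idle, it draws one of its links $v$ uniformly. With probability $\varphi(b_v)$ it transmits on $v$, and otherwise it is silent. Such a transmission is a \emph{probe}. If the probe succeeds, the station holds $v$ from the next slot on.
\item[(c)] If $q>0$ and it holds $v$, it transmits on $v$. Whatever the outcome, it then \emph{releases} $v$ and becomes idle with probability
\begin{equation}\label{e:release}
\frac{1}{2m(q)}\exp\bigl(-\beta(q)R_v\bigr).
\end{equation}
\end{itemize}
At the end of the slot it applies the following \emph{updating rule}.
\begin{itemize}
\item[(d)] A failed probe on $v$ increases $b_v$ by one. A successful probe on $v$ sets $b_v=0$ and $(a,k)=(0,0)$.
\item[(e)] After a transmission of type (c), the pair $(a,k)$ becomes $(a+1,k+g_t^i)$. If now $a\ge m(q)$, a \emph{measurement} is complete: the station sets $R_v=k/a$ and then $(a,k)=(0,0)$.
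\end{itemize}

\begin{definition}
The \emph{payoff-based access procedure} is the procedure in which every station follows rules \textup{(a)--(e)}.
\end{definition}

A probe fails whenever an adjacent link is used. Hence, if the held links form an independent set in one slot, they do so in the next. We take as state space all the states with this property. We denote by $x_0$ the state in which all stations are empty and idle, all counters are $0$ and all estimates are $1$.

\subsection{Main result}

\begin{theorem}\label{t:main}
For every conflict graph, every $\mu\in(0,1]^V$ and every $\lambda$ in the interior of $\Lambda$, the payoff-based access procedure is stable.
\end{theorem}

For the second result, each station has one link and $\mu\equiv1$. Under polynomial backoff with exponent $\alpha$, a station with a nonempty queue transmits with probability $(1+b)^{-\alpha}$. Its counter $b$ is the number of its collisions since its last success. On complete graphs this procedure is optimal for every $\alpha>1$ \cite{hlr}.

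\begin{theorem}\label{t:backoff}
Let $\alpha>1$ and $\rho\in(0,1)$. There are a conflict graph and a vector $\lambda$ in the interior of $\rho\Lambda$ such that polynomial backoff with exponent $\alpha$, started from the empty state, satisfies
\[
\PP\Bigl(\liminf_{t\to\infty}\frac1t\sum_iQ_i(t)>0\Bigr)>0 .
\]
\end{theorem}

\paragraph{Comments on the result.}
The same rule works for all networks, and the stations do not even need a bound on $N$. Theorem~\ref{t:main} concerns capacity and gives no useful bound on delay. On general graphs, polynomial delay with polynomial computation is excluded under standard complexity assumptions, even for centralized schedulers \cite{stt}.

Several features of the rule have precedents. Keeping the medium after a success is the principle of Reservation Aloha \cite{cro}. Releasing it with a probability that decreases slowly with the queue length comes from \cite{rss,sst}. Counters of failures are those of backoff protocols. The exponent $\beta R_v$, with $R_v$ learned from realized payoffs, is taken from \cite{bf}.

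\paragraph{Comments on the assumptions.}
The symmetry of conflicts cannot simply be dropped. Suppose that stations $1$ and $2$ always succeed, and that station $3$ succeeds only when both are silent. A centralized scheduler can offer the rates $(0.5,0.5,0.5)$. Suppose that some procedure is stable for $\lambda=(0.4,0.4,0.4)$. Stations $1$ and $2$ evolve independently, and in the limit each transmits with probability $0.4$. Station $3$ is then served at rate at most $0.36$, a contradiction.

\subsection{Examples}

\paragraph{A star.} One station is in conflict with $d$ others, which have no conflict among themselves, and $\mu\equiv1$. With independent transmissions, a common rate $\lambda$ must satisfy $\lambda\le(1-\lambda)^d$, so that $\lambda=O(\ln d/d)$. Our procedure is stable for every $\lambda\in(0,1/2)$. The leaves come to transmit at the same time, although they never observe one another.

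\paragraph{Channels of unknown quality.} Each station has one link to each of several channels, and links to the same channel are in conflict. Station $i$ has reliability $\mu_{ij}$ on channel $j$. The procedure is stable as soon as $0<\lambda_i<\sum_jP_{ij}\mu_{ij}$ for all $i$, for some doubly substochastic matrix $P$.

\paragraph{A trap for backoff.} Let $N\ge24$ be a multiple of $12$. Let $\mathcal G_N$ be the graph on $\mathbb Z/N\mathbb Z$ in which two distinct vertices are adjacent unless their difference is $\pm1$, $\pm2$ or a multiple of $4$. The residue classes modulo $4$ are independent sets, so every common rate $\lambda\in(0,1/4)$ is interior to $\Lambda$. We shall see that backoff can rotate forever through the sets $\{j,j+1,j+2\}$, and is unstable for $\lambda\in(3/N,1/4)$.

\section{Preliminaries to the proof, related work}\label{s:prel}

We first state an averaging principle for processes whose transition probabilities are known only up to a multiplicative error. We then compare it with the argument of \cite{bf}.

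\subsection{A general framework}

Let $\cJ$ be a nonempty family of at most $M$ subsets of $V$, and let $u\in\mathbb R_+^V$. Put
\[
u(\sigma)=\sum_{v\in\sigma}u_v,\qquad Z=\sum_{\sigma\in\cJ}e^{u(\sigma)},\qquad \pi(\sigma)=\frac{e^{u(\sigma)}}Z .
\]
Let $(\sigma_k)_{0\le k\le K}$ be a $\cJ$-valued process adapted to a filtration $(\mathcal F_k)_k$. Let $E_0\supseteq E_1\supseteq\cdots$ be events with $E_k\in\mathcal F_k$. Assume that there is $\Gamma\ge1$ such that, for all $k<K$ and $\sigma'\in\cJ$,
\begin{equation}\label{e:H0}\tag{$H_0$}
\Gamma^{-1}e^{-u(\sigma_k\setminus\sigma')}\le\PP(\sigma_{k+1}=\sigma'\mid\mathcal F_k)\le\Gamma e^{-u(\sigma_k\setminus\sigma')}\qquad\text{on }E_k .
\end{equation}
The process need not be Markovian.

\begin{proposition}\label{p:avg}
Under \eqref{e:H0}, for every $\sigma\in\cJ$,
\[
\EE\Bigl[\frac1K\sum_{k<K}\ind_{E_k}\frac{\ind_{\{\sigma_k=\sigma\}}}{\pi(\sigma)}\Bigr]\le\Gamma^{2M}\Bigl(1+\frac{MZ}K\Bigr).
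\]
\end{proposition}

The proof is in Section~\ref{a:avg}.

\subsection{The payoff-based Markovian procedure}

In \cite{bf}, which builds on Bena\"im and Raimond \cite{br}, a player draws her action $s_{n+1}$ from a Metropolis kernel with invariant measure $\pi_n(s)\propto\pi_0(s)\exp(\beta_nR_n(s))$. The analysis shows that the ratio $\ind_{\{s_{n+1}=s\}}/\pi_n(s)$ behaves on average like $1$, although $\pi_n$ is not the conditional law of the action. The error is written as a martingale, a telescoping sum and a small remainder, by means of Poisson's equation. The condition $\beta_n=o(\ln n)$ keeps the solution of this equation below every power of $n$.

Proposition~\ref{p:avg} controls the same ratio. The argument of \cite{bf} needs a kernel which varies slowly, and ours does not: counters are reset, and short queues fluctuate. We therefore use telescoping sums of indicator functions instead, and we lose a factor $\Gamma^{2M}$. This loss will be small on the exponential scale, which is enough to imitate Max-Weight. For a fixed chain, a comparison of this kind is obtained in \cite{sst} from the Markov chain tree theorem.

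\section{Proof of the main result}\label{s:proof}

Fix the network and a vector $\lambda$ in the interior of $\Lambda$. For a state $x$ with queue lengths $q_i$, let $\|x\|$ be the largest of its queue lengths and counters. We start the chain from $x$ and set
\[
W=\beta(\|x\|),\qquad w_i=\beta(q_i),\qquad u_v=w_{i(v)}\mu_v,
\]
\[
T_0=\lceil e^{(N+1)W}\rceil,\qquad K=\lceil e^{(N+2)W}\rceil,\qquad T=T_0+2K .
\]
The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\|x\|\to\infty$ and are uniform in $x$. All inequalities are meant for $\|x\|$ large enough.

Station $i$ is \emph{heavy} if $q_i\ge2T$, and \emph{light} otherwise. A link is heavy if its owner is. Since $W^2=\ln(e+\|x\|)$, we have $T=\|x\|^{o(1)}$. Thus all queues and counters stay below $2\|x\|$ up to time $T$, and a heavy queue stays in $[q_i/2,3q_i/2]$. It follows that, for $t\le T$,
\begin{equation}\label{e:bounds}
\begin{aligned}
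&\beta(Q_i(t))\le W+1,\quad m(Q_i(t))=O(W^4),\quad 1/\varphi(b_v(t))=O(W^2) &&\text{for all $i$ and $v$},\\
&Q_i(t)\ge T,\quad |\beta(Q_i(t))-w_i|\le1,\quad m(Q_i(t))\ge\ln^2T &&\text{for heavy $i$},\\
&\beta(Q_i(t))\le\beta(3T)=O(\sqrt W) &&\text{for light $i$}.
\end{aligned}
\end{equation}
We realize the procedure with independent uniform variables $U_i(t)$ and $U_i'(t)$ on $[0,1]$. In rule (b), station $i$ probes if $U_i(t)\le\varphi(b_v)$. In rule (c), it releases its link if $U_i'(t)$ is at most \eqref{e:release}.

Theorem~\ref{t:main} will follow from the next statement, which says that the procedure performs like Max-Weight over the first $T$ slots.

\begin{theorem}\label{t:mw}
We have
\[
\frac1T\,\EE_x\sum_{t<T}\ \sum_{i\ \mathrm{heavy}}w_ig_t^i\ \ge\ \max_{\sigma\in\cI}u(\sigma)-o(W).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{t:mw}}

\begin{proof}
Fix $\eta\in(0,1)$; the $o(\cdot)$ terms may depend on $\eta$. Let $\cJ$ be the family of independent sets of heavy links, and let $M=|\cI|$. Put $u^*=\max_{\sigma\in\cJ}u(\sigma)$. By \eqref{e:bounds},
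\begin{equation}\label{e:ustar}
u^*\ge\max_{\sigma\in\cI}u(\sigma)-o(W).
\end{equation}
Let $\sigma(t)\in\cJ$ be the set of heavy links held at the beginning of slot $t$. Put $t_k=T_0+2k$ and $\sigma_k=\sigma(t_k)$, and let $\mathcal F_k$ be the history before slot $t_k$.

\medskip\noindent\emph{The estimates.}
Let $\ell=(\ln T)^{3/2}$. Let $G_t$ be the following event: for every heavy link $v$, and every interval $I\subseteq[0,t)$ of at least $\ell$ slots throughout which $v$ is held, the number of successes on $v$ in $I$ is within $\eta|I|$ of $\mu_v|I|$. Let $B$ be the event that every heavy link begins and completes a measurement in $[0,T_0)$. The events $E_k=B\cap G_{t_k}$ decrease, and $E_k\in\mathcal F_k$. By Lemmas~\ref{l:noise} and~\ref{l:explore}, $\PP(E_K)=1-o(1)$.

On $E_k$, consider the estimate of a heavy link $v$ at the beginning of slot $t\in\{t_k,t_k+1\}$. It comes from a measurement of at least $\ln^2T$ slots, all of which except possibly the last lie in $[0,t_k)$. Hence $|R_v-\mu_v|\le2\eta$, and \eqref{e:bounds} gives
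\begin{equation}\label{e:energy}
\bigl|\beta(Q_{i(v)}(t))R_v-u_v\bigr|\le3\eta W .
\end{equation}

\medskip\noindent\emph{Verification of \eqref{e:H0}.}
Work on $E_k$, write $\sigma=\sigma_k$, and let $\sigma'\in\cJ$. If $\sigma_{k+1}=\sigma'$, each $v\in\sigma\setminus\sigma'$ is released in one of the slots $t_k$ and $t_k+1$. By \eqref{e:energy}, this requires $U'_{i(v)}(t)\le\exp(-u_v+3\eta W)$ in that slot. These links have distinct owners, so
\[
\PP(\sigma_{k+1}=\sigma'\mid\mathcal F_k)\le2^N\exp\bigl(-u(\sigma\setminus\sigma')+3N\eta W\bigr).
\]
For the lower bound, consider the following scenario.
\begin{itemize}
\item In slot $t_k$, no station probes. The links of $\sigma\cap\sigma'$ are kept, and all other held links, heavy or light, are released.
\item In slot $t_k+1$, the links of $\sigma\cap\sigma'$ are kept. Each $v\in\sigma'\setminus\sigma$ is probed and has $c_v(t_k+1)=1$. There is no other probe.
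\end{itemize}
Since $\sigma'$ is independent, the owners of the links of $\sigma'\setminus\sigma$ are distinct, they are idle in the second slot, and their probes succeed. Thus $\sigma_{k+1}=\sigma'$.

An idle station is silent with probability at least $1/2$, and a heavy link is kept with probability at least $1/2$. By \eqref{e:bounds}, each required probe, and each release of a light link, has probability $e^{-o(W)}$. By \eqref{e:bounds} and \eqref{e:energy}, the release of $v\in\sigma\setminus\sigma'$ has probability at least $\exp(-u_v-3\eta W-o(W))$. Therefore \eqref{e:H0} holds with $\Gamma=e^{4N\eta W}$.

\medskip\noindent\emph{The held links.}
We have $Z\le Me^{NW}$, so $MZ\le K$. If $u(\sigma)<u^*-9NM\eta W$, then $\pi(\sigma)\le e^{-9NM\eta W}$, and Proposition~\ref{p:avg} gives
\[
\frac1K\sum_{k<K}\PP(E_k,\ \sigma_k=\sigma)\le2\Gamma^{2M}\pi(\sigma)\le2e^{-NM\eta W}=o(1).
\]
Since $\PP(E_K)=1-o(1)$ and $0\le u(\cdot)\le NW$ on $\cJ$, we obtain
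\[
\frac1K\sum_{k<K}\EE\,u(\sigma_k)\ge u^*-9NM\eta W-o(W).
\]
In any slot, a heavy link is released with probability at most $1/\ln^2T$. Hence $\EE\,u(\sigma(t_k+1))\ge\EE\,u(\sigma_k)-o(W)$. As $2K/T\to1$,
\begin{equation}\label{e:held}
\frac1T\sum_{t<T}\EE\,u(\sigma(t))\ge u^*-9NM\eta W-o(W).
\end{equation}

\medskip\noindent\emph{The successes.}
For each heavy link, consider the maximal intervals of $[0,T)$ throughout which it is held. Let $J$ be the total number of these intervals. The bound on the release probability gives $\EE J\le N(1+T/\ln^2T)$, so that $\ell\,\EE J=o(T)$. On $G_T$, an interval $I$ associated with $v$ contains at least $(\mu_v-\eta)|I|-\ell$ successes on $v$, whether or not $|I|\ge\ell$. So, on $G_T$,
\[
\sum_{t<T}\ \sum_{i\ \mathrm{heavy}}w_ig_t^i\ge\sum_{t<T}u(\sigma(t))-N\eta WT-W\ell J .
\]
Take expectations, and use $\PP(G_T)=1-o(1)$, \eqref{e:ustar} and \eqref{e:held}. The left-hand side of the theorem is at least $\max_{\cI}u-10NM\eta W-o(W)$. Since $\eta$ is arbitrary, the result follows.
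\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We add the counters to the Lyapunov function of \cite{rss,ss}. Let
\[
\Phi(x)=\sum_iF(q_i)+\sum_vb_v,\qquad F(q)=\int_0^q\beta(y)\,dy .
\]
Since $\beta\ge1$, we have $\Phi(x)\ge\|x\|$. We claim that, for $\|x\|$ large, there is a random variable $D$ such that
\begin{equation}\label{e:D}
\Phi(X_T)-\Phi(x)\le D,\qquad |D|=O(WT),\qquad\EE_xD\le-T .
\end{equation}

\paragraph{The norm is attained by a queue.}
Take $D=\sum_i\bigl(F(Q_i(T))-F(q_i)\bigr)+NT$. At most $N$ counters increase in a slot, so the first two properties follow from \eqref{e:bounds}. Also by \eqref{e:bounds}, a light station contributes $o(W)T$ to the sum, and a heavy station contributes at most
\[
w_i\bigl(Q_i(T)-q_i\bigr)+T=w_i\sum_{t<T}\bigl(A_i(t)-g_t^i\bigr)+T .
\]
Theorem~\ref{t:mw} yields $\EE_xD\le T\bigl(\sum_iw_i\lambda_i-\max_{\cI}u+o(W)\bigr)$. Choose $\varepsilon>0$ with $\lambda+(\varepsilon,\dots,\varepsilon)\in\Lambda$. Since $u(\sigma)=\sum_iw_ir_i(\sigma)$, we have $\sum_iw_i(\lambda_i+\varepsilon)\le\max_{\cI}u$. In the present case $\max_iw_i=W$. Hence $\EE_xD\le T(-\varepsilon W+o(W))\le-T$.

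\paragraph{The norm is attained by a counter.}
Let $b_v=\|x\|$, and let $H$ be the event that a probe on $v$ succeeds before time $T$. By Lemma~\ref{l:explore}, $\PP(H)=1-o(1)$. On $H$ we have $b_v(T)\le T$. So there is a constant $C\ge1$ such that
\[
\Phi(X_T)-\Phi(x)\le CWT-\|x\|\ind_H .
\]
Since $\|x\|\ge3CWT$, the variable $D=CWT(1-3\cdot\ind_H)$ satisfies \eqref{e:D}.

\paragraph{Conclusion.}
By \eqref{e:D}, and because $W^2T=o(\|x\|)$, there is $s_0$ such that for $\|x\|>s_0$
\[
\EE_x\Phi(X_T)^2\le\Phi(x)^2-2\Phi(x)T+O(W^2T^2)\le\Phi(x)^2-\|x\|T .
\]
Write $|Q|=\max_iQ_i$. For such $x$ and $t<T$ we have $1+|Q(t)|\le2\|x\|$. Let $\cK=\{x:\|x\|\le s_0\}$, and redefine $T(x)=1$ on $\cK$. There is then a constant $C'$ such that, for every state $x$,
\begin{equation}\label{e:drift}
\EE_x\Phi(X_{T(x)})^2-\Phi(x)^2\le-\frac12\,\EE_x\sum_{t<T(x)}\bigl(1+|Q(t)|\bigr)+C'\ind_{\cK}(x).
\end{equation}
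We apply \eqref{e:drift} at the stopping times $n_0=0$, $n_{j+1}=n_j+T(X_{n_j})$.

Summing up to the first $j$ with $X_{n_j}\in\cK$ shows that $\cK$ is reached in mean time at most $2\Phi(x)^2$. By Lemma~\ref{l:return}, from any state of $\cK$ the chain visits $x_0$ within $n_*$ slots with probability at least $p_*>0$. The function $\Phi$ is bounded on the states accessible from $\cK$ in $n_*$ slots. By repeated trials, $x_0$ is therefore reached in finite mean time from every state. The state $x_0$ has finitely many successors and is one of them, so it is positive recurrent and aperiodic.

Summing \eqref{e:drift} over the indices $j$ with $n_j<n$, of which there are at most $n$, gives
\[
\frac1n\sum_{t<n}\EE_x|Q(t)|\le\frac{2\Phi(x)^2}n+2C' .
\]
The law of $X_t$ converges to the invariant distribution. By Fatou's lemma, $|Q|$ has finite mean under this distribution. \qed

\appendix
\section{Appendix}

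\subsection{A general result}\label{a:avg}

\begin{proof}[Proof of Proposition~\ref{p:avg}]
We use the classical balance of flows across a cut. Put
\[
y(\sigma)=e^{-u(\sigma)}\sum_{k<K}\PP(E_k,\ \sigma_k=\sigma),\qquad
f(\sigma,\sigma')=\sum_{k<K}\PP(E_k,\ \sigma_k=\sigma,\ \sigma_{k+1}=\sigma').
\]
Since $u(\sigma)-u(\sigma\setminus\sigma')=u(\sigma\cap\sigma')$, assumption \eqref{e:H0} gives
\begin{equation}\label{e:flow}
\Gamma^{-1}y(\sigma)e^{u(\sigma\cap\sigma')}\le f(\sigma,\sigma')\le\Gamma y(\sigma)e^{u(\sigma\cap\sigma')} .
\end{equation}
Order the elements of $\cJ$ so that the values of $y$ are $y_1\ge\dots\ge y_{|\cJ|}$. For $j<|\cJ|$, let $\mathcal A$ consist of the first $j$ elements. The events $E_k$ decrease, so the sum $\sum_{k<K}\ind_{E_k}\bigl(\ind_{\mathcal A}(\sigma_k)-\ind_{\mathcal A}(\sigma_{k+1})\bigr)$ telescopes and is at most $1$. Taking expectations,
\[
\sum_{\sigma\in\mathcal A,\ \sigma'\notin\mathcal A}f(\sigma,\sigma')\le1+\sum_{\sigma\in\mathcal A,\ \sigma'\notin\mathcal A}f(\sigma',\sigma).
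\]
Let $c=\sum_{\sigma\in\mathcal A,\,\sigma'\notin\mathcal A}e^{u(\sigma\cap\sigma')}\ge1$. By \eqref{e:flow}, $\Gamma^{-1}y_jc\le1+\Gamma y_{j+1}c$, and so $y_j\le\Gamma^2(y_{j+1}+1)$. By induction, $y_1\le\Gamma^{2M}(y_{|\cJ|}+M)$. Moreover $y_{|\cJ|}\le K/Z$, because $\sum_\sigma y(\sigma)e^{u(\sigma)}\le K$. The expectation to be bounded equals $Zy(\sigma)/K$, and the result follows.
\end{proof}

\subsection{Analysis of the estimates}

We keep the notation of Section~\ref{s:proof}. The first lemma shows that probes do little harm to a link which is held for a long time.

\begin{lemma}\label{l:noise}
For every fixed $\eta\in(0,1)$, we have $\PP(G_T)=1-o(1)$.
\end{lemma}

\begin{proof}
Choose an integer $b_*$ with $N\varphi(b_*)\le\eta/4$. For an interval $I$, let $P(I)$ be the number of pairs $(i,t)$ with $t\in I$ and $U_i(t)\le\varphi(b_*)$. By Hoeffding's inequality, there is $c>0$ such that
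\begin{equation}\label{e:hoeff}
P(I)\le\frac\eta2|I|\qquad\text{and}\qquad\Bigl|\sum_{t\in I}c_v(t)-\mu_v|I|\Bigr|\le\frac\eta4|I|\quad\text{for all }v,
\end{equation}
except with probability $(2|V|+1)e^{-c|I|}$. Since $T^2e^{-c\ell}\to0$, with probability $1-o(1)$ the inequalities \eqref{e:hoeff} hold for all $I\subseteq[0,T)$ with $|I|\ge\ell$.

Let a heavy link $v$ be held throughout such an interval. It is used in every slot of $I$. An adjacent link $v'$ is not held during $I$, so it is used only by probes, and all these probes fail. After the first $b_*$ of them, the counter of $v'$ is at least $b_*$ until the end of $I$. Every later probe on $v'$ in $I$ is therefore counted by $P(I)$. Thus $v$ suffers at most $|V|b_*+P(I)\le3\eta|I|/4$ collisions in $I$. In the other slots it succeeds exactly when $c_v(t)=1$. The conclusion follows from \eqref{e:hoeff}.
\end{proof}

\begin{lemma}\label{l:explore}
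With probability $1-o(1)$, every link is successfully probed in $[0,T_0)$, and every heavy link begins and completes a measurement in $[0,T_0)$.
\end{lemma}

\begin{proof}
Fix a link $v$ with owner $i$, and consider two consecutive slots. Suppose that in the first one no station probes, all held links are released, and a packet arrives at $i$. Suppose that in the second one $i$ probes $v$ successfully while all other stations are silent. By \eqref{e:bounds}, and since all estimates are at most $1$, this has conditional probability at least $e^{-NW-o(W)}$, whatever the past.

Now let $v$ be heavy. Let $m_-$ and $m_+$ be the least and largest values of $m$ on $[q_i/2,3q_i/2]$. For $\|x\|$ large, $m_+\le2m_-$. After a successful probe, the first measurement is completed with probability at least $(1-1/(2m_-))^{2m_-}\ge1/4$.

Cut $[0,T_0)$ into blocks of $m(2\|x\|)+2=O(W^4)$ slots. There are $e^{(N+1)W-o(W)}$ complete blocks. In each of them, the required event occurs with conditional probability at least $e^{-NW-o(W)}$. So it occurs in some block with probability $1-o(1)$. A union bound over $v$ ends the proof.
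\end{proof}

\subsection{Stability}

\begin{lemma}\label{l:return}
For every $s_0$ there are an integer $n_*$ and $p_*>0$ such that, from every state $x$ with $\|x\|\le s_0$, the chain visits $x_0$ within $n_*$ slots with probability at least $p_*$.
\end{lemma}

\begin{proof}
We describe a path to $x_0$. Along it, all transmissions succeed, and there are no arrivals and no probes except those mentioned. In the first slot, all held links are released.

Next we treat the links one at a time. For a link $v$ with owner $i$, a packet first arrives at $i$, whose queue length becomes some $q\ge1$. Station $i$ then probes $v$, holds it for $m(q)$ slots and releases it. A packet arrives at $i$ in each of these $m(q)+1$ slots, so its queue length remains $q$. At the end, $b_v=0$ and $R_v=1$.

Finally, each station in turn probes a link and holds it until its queue is empty. Counters and estimates do not change, and one slot later the state is $x_0$.

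Along this path, queues and counters are at most $s_0+|V|$. Its length is therefore bounded. The probability of each step is bounded below in terms of $s_0$, the network and $\lambda$, because $0<\lambda_i<1$, $\mu_v>0$ and $0\le R_v\le1$.
\end{proof}

\subsection{Instability of polynomial backoff}

We prove Theorem~\ref{t:backoff}; the notation of Section~\ref{s:proof} is no longer in force. Under backoff, a successful station tends to keep the medium until its queue is empty. This capture effect is the source of stability in \cite{hlr}. Ghaderi, Borst and Whiting \cite{gbw} showed that a similar effect can destabilize carrier-sensing protocols near capacity. We use a different graph, on which the order of service is forced.

Choose a multiple $N$ of $12$ with $3/N<\rho/4$. Consider $\mathcal G_N$ with a common arrival rate $\lambda\in(3/N,\rho/4)$, which is interior to $\rho\Lambda$. Stations are indexed modulo $N$. The following facts are immediate from the definition of $\mathcal G_N$.
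\begin{itemize}
\item[(G1)] The only edge inside $\{j,j+1,j+2,j+3\}$ joins $j$ and $j+3$.
\item[(G2)] Every station outside this set is adjacent to $j+1$ or to $j+2$.
\end{itemize}
The ratio $(1-\theta^{-3})/(1-\theta^{-N})$ tends to $3/N$ as $\theta\downarrow1$, and to $1$ as $\theta\to\infty$. So there is $\theta>1$ with
\begin{equation}\label{e:theta}
1-\theta^{-3}=\lambda(1-\theta^{-N}).
\end{equation}
Put $p(b)=(1+b)^{-\alpha}$, and fix exponents
\[
\frac1{2\alpha}<\kappa<\frac1{\alpha+1}<\kappa'<\frac1\alpha,\qquad \max\{\alpha\kappa',(\alpha+1)\kappa\}<\gamma<1 .
\]
Given $\delta\in(0,1)$, we call a state \emph{$(j,n)$-regular} if
\begin{itemize}
\item[(R1)] the counters of $j$, $j+1$ and $j+2$ are at most $1$, and every other station has a nonempty queue and a counter in $[n^\kappa,n^{\kappa'}]$;
\item[(R2)] $\delta n\le Q_j\le n$, \ $\min\{Q_{j+1},Q_{j+2}\}\ge Q_j+\delta n$, \ and \ $Q_{j+3}\ge\delta n$.
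\end{itemize}

\begin{lemma}\label{l:phase}
For every $\delta$ there is $c\in(0,1)$ with the following property. For $n$ large and any $(j,n)$-regular initial state, there is a stopping time $D$ such that, with probability at least $1-n^{-c}$:
\begin{itemize}
\item[\textup{(i)}] $|D-Q_j(0)/(1-\lambda)|\le n^{1-c}$ and $Q_j(D)\le n^{1-c}$;
\item[\textup{(ii)}] before time $D$, the number of arrivals at each station is within $n^{1-c}$ of $\lambda D$, stations $j+1$ and $j+2$ each serve at least $D-n^{1-c}$ packets, and each station other than $j,j+1,j+2$ serves at most $n^{1-c}$;
\item[\textup{(iii)}] the state at time $D$ satisfies \textup{(R1)} for $(j+1,\theta n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let a nonempty station $i$ transmit when $U_i(t)\le p(b_i)$, where the $U_i(t)$ are independent and uniform. Put $h=\lceil\ln^2n\rceil$, $B=(\theta n)^\kappa$ and $B'=(\theta n)^{\kappa'}$. Call a slot \emph{marked} if $U_i(t)\le n^{-\alpha\kappa}$ for some $i$. Call a station \emph{outer} if it is not one of $j,\dots,j+3$. Let $E$ be the event that, during the first $2n$ slots:
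\begin{itemize}
\item[(E1)] the number of arrivals at each station before each time $t$ is within $n^{2/3}$ of $\lambda t$;
\item[(E2)] there are at most $\sqrt n$ marked slots, they are more than $h$ apart, and none is among the first $h$;
\item[(E3)] each station has $U_i(t)\le2^{-\alpha}$ at least once in any $h$ consecutive slots;
\item[(E4)] each station has $U_i(t)\le p(B)$ in at least $B$ of the first $\lfloor\delta n\rfloor$ slots;
\item[(E5)] each station has $U_i(t)\le n^{-\alpha\kappa'}$ in fewer than $B'-n^{\kappa'}-1$ slots.
\end{itemize}
Each condition fails with probability at most a negative power of $n$. For (E1), (E3) and (E4), use Chernoff bounds and $1-\alpha\kappa>\kappa$. For (E2) and (E5), use Markov's inequality together with $2\alpha\kappa>1$ and $1-\alpha\kappa'<\kappa'$. By (E5), no counter exceeds $B'$.

\medskip\noindent\emph{Station $j$ empties its queue.}
Work on $E$, and let $\tau$ be the first time at which $Q_j=0$. A station whose counter is at least $n^\kappa$ transmits only in marked slots. We argue by induction on the marked slots before $\tau$. Each of them finds $j$, $j+1$ and $j+2$ with counter $0$. These three stations transmit, so no other station succeeds, by (G1) and (G2). Their counters become at most $1$. By (E2), (E3) and (G1), they return to $0$ within $h$ slots, hence before the next marked slot. The same argument covers the first $h$ slots. So each of the three stations succeeds in all but $O(h\sqrt n)$ slots, and (E1) gives $\tau=Q_j(0)/(1-\lambda)+O(n^{2/3})$.

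Let $H=Q_j(0)/(1-\lambda)+\delta n/2\le2n$. By (R2) and (E1), the queues of $j+1$, $j+2$ and $j+3$ are nonempty up to time $H$. By (G1), stations $j$ and $j+3$ do not disturb $j+1$ and $j+2$. The induction thus continues up to time $H$ for the latter two stations. Their counters remain at most $1$, and they succeed in all but $O(h\sqrt n)$ slots. By (G2), no outer station succeeds. Since $\tau\ge\delta n$, condition (E4) shows that the outer counters are at least $B$ throughout $[\tau,H]$.

Let $D$ be the first time after $\tau$ at which $b_{j+3}=0$ and $b_j\ge B$. At this time $Q_j>0$, since $b_j>0$. The lemma follows if we show that $D-\tau\le n^{(1+\gamma)/2}$, except with probability at most a negative power of $n$.

To this end we modify the dynamics after $\tau$. An outer station now uses the probability $\min\{p(b),n^{-\alpha\kappa}\}$. Station $j+3$ always has a packet and uses the probability $\max\{p(b),p(B')\}$. On $E$, this changes nothing up to time $H$, so it suffices to bound $D-\tau$ for the modified dynamics. Below, $C$ and $c_1,c_2,c_3$ are positive constants which do not depend on $n$ or on the state.

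\medskip\noindent\emph{Station $j+3$ succeeds once.}
Start from any state, with $Q_j=q$, and consider $L=4q+\lceil n^\gamma\rceil$ slots. Call a slot \emph{open} if it begins with $Q_j=0$ or $b_j\ge1$. In any other slot $j$ transmits, so either it serves a packet or the next slot is open. With probability $1-o(1)$, at most $L/3$ packets arrive at $j$. There are then at least $(L-q-L/3-1)/2\ge L/5$ open slots. In each open slot, $j+3$ succeeds with conditional probability at least $p(B')/4$. Since $\gamma>\alpha\kappa'$, it succeeds within $L$ slots with probability $1-o(1)$. With probability $\lambda$, a packet arrives at $j$ at the end of the slot of this first success. We then have $b_{j+3}=0$ and $Q_j>0$.

\medskip\noindent\emph{Station $j+3$ captures the medium.}
Start from a state with $b_{j+3}=0$, $Q_j>0$ and $b_j=b<B$. Station $j+3$ transmits in every slot until one of its neighbors collides with it. We call this a \emph{round}, and we end the round at the next transmission by $j+3$ or by one of its neighbors. The round is \emph{won} if this transmission is a success of $j+3$, and \emph{lost} otherwise.

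In each slot before the collision, $j$ transmits with probability $p(b)$. In any slot, some outer station transmits with probability at most $Nn^{-\alpha\kappa}\le Cp(b)$. After the collision, $j+3$ transmits with probability $2^{-\alpha}$. This has four consequences.
\begin{itemize}
\item Station $j$ takes part in the collision with probability at least $c_1$.
\item With probability at least $c_2$, it takes part and the round is won in the next slot.
\item The round is lost with probability at most $2^\alpha(1+C)p(b)$.
\item The mean length of the round is at most $1/p(b)+2^\alpha$.
\end{itemize}
Play rounds until one is lost or $D$ is reached. The counter $b_j$ does not decrease in a won round, and the mean number of rounds begun with a given value of $b_j$ is at most $1/c_1$. Since $\alpha>1$, there is an integer $b_*$ with $2^\alpha(1+C)\sum_{b\ge b_*}p(b)\le c_1/2$. With probability at least $c_2^{b_*}$, the counter reaches $b_*$ without a loss. So $D$ is reached without a loss with probability at least $c_2^{b_*}/2$. The mean total length of the rounds is $O(B^{\alpha+1})=o(n^\gamma)$, so their total length is at most $n^\gamma$ with probability $1-o(1)$.

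\medskip\noindent\emph{Repetition.}
By the last two steps, from any state with $Q_j=q$, time $D$ is reached within $4q+3n^\gamma$ slots with probability at least $c_3$. The queue $Q_j$ never exceeds the time elapsed since $\tau$. So $k$ successive attempts take at most $5^kn^\gamma$ slots, and they all fail with probability at most $(1-c_3)^k$. It remains to take $k=\lfloor(1-\gamma)\ln n/(2\ln5)\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:backoff}]
Let $r$ be a large integer, and put $s_j=r\theta^j$ for $j\in\mathbb Z$. We compare the process with the ideal trajectory in which station $j$ is served at unit rate during $[s_{j-3},s_j]$ and is empty at time $s_j$. This trajectory is consistent, because \eqref{e:theta} says that $s_j-s_{j-3}=\lambda(s_j-s_{j-N})$. At time $s_{j-1}$, its queue lengths are $(1-\lambda)(s_k-s_{j-1})$ for $k=j,j+1,j+2$, and $\lambda(s_{j-1}-s_{j+3-N})$ for station $j+3$. Choose $\delta$ so small that these values satisfy (R2) for $(j,s_j)$ with strict inequalities. By scaling, $\delta$ does not depend on $j$ or $r$.

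Put $\tau_j=s_j$ for $j\le0$, and start the process at time $\tau_0=r$. We construct stopping times $\tau_1<\tau_2<\cdots$ such that the state at time $\tau_j$ is $(j+1,s_{j+1})$-regular and, for $k=j+1,\dots,j+N$,
\begin{equation}\label{e:inv}
Q_k(\tau_j)=\lambda(\tau_j-\tau_{k-N})-(\tau_j-\tau_{k-3})\ind_{\{k\le j+3\}}+O(s_j^{1-c}).
\end{equation}
Here and below, the implied constants do not depend on $j$ or $r$. For $j=0$, choose positive queue lengths satisfying \eqref{e:inv} with error at most $2$. Give the counter $0$ to stations $1,2,3$, and the counter $\lceil s_1^\kappa\rceil$ to the others.

Suppose that $\tau_{j-1}$ has been constructed. Apply Lemma~\ref{l:phase} with $n=s_j$, put $\tau_j=\tau_{j-1}+D$, and assume that (i)--(iii) hold. By (i) and (ii), the largest error in \eqref{e:inv} grows by at most $2s_j^{1-c}$. These increments form a geometric sequence, so \eqref{e:inv} holds at time $\tau_j$. By (i), and by \eqref{e:inv} at time $\tau_{j-1}$,
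\[
\tau_j-\tau_{j-3}=\lambda(\tau_j-\tau_{j-N})+O(s_j^{1-c}).
\]
Put $d_j=\tau_j-\tau_{j-3}$. Since $3$ divides $N$, this reads
\[
(1-\lambda)d_j=\lambda\sum_{l=1}^{N/3-1}d_{j-3l}+O(s_j^{1-c}).
\]
The numbers $\bar d_j=s_j-s_{j-3}$ satisfy the same recursion without error, and its coefficients are positive. Hence
\[
|d_j/\bar d_j-1|\le\max_{l<j}|d_l/\bar d_l-1|+O(s_j^{-c}).
\]
It follows that $d_j/\bar d_j=1+O(r^{-c})$, and then that $\tau_j/s_j=1+O(r^{-c})$. By \eqref{e:inv}, the queues at time $\tau_j$ are within $O(r^{-c}s_j)$ of their ideal values. So (R2) holds for $(j+1,s_{j+1})$ if $r$ is large, and (R1) holds by (iii).

By the strong Markov property, the construction fails with probability at most $\sum_{j\ge1}s_j^{-c}<1/2$. When it does not fail, (R2) and (ii) give $Q_{j+3}\ge\delta s_j/2$ throughout $[\tau_{j-1},\tau_j]$, for every $j\ge1$. The total queue length then grows linearly.

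Finally, our initial state is accessible from the empty state. Let every station receive a packet, so that all collide and have counter $1$. Let them remain silent while the queues fill to the required lengths, with one extra packet at each of the stations $1,2,3$. Let the other stations then transmit together until their counters have the required value. They all collide each time, since every vertex has degree $3N/4-4>3$. Then let stations $1,2,3$ transmit once, the others being silent. This sequence of events has positive probability.
\end{proof}

\end{document}
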